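\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\K}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\TT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\ad}{ad}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\title[Well-posedness at the random Sobolev threshold]{Nonlinear Schr\"odinger equations down to the threshold of the random Sobolev embedding}
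\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In dimension $d$, a Gaussian eigenfunction series $\sum\lambda_n^{-\alpha/2}g_n\varphi_n$ is a bounded function if $\alpha>d/2$, and is not a function otherwise. We prove that nonlinear Schr\"odinger equations of any degree are almost surely locally well posed in this whole range. This holds for the harmonic oscillator on $\R^d$, where the Sobolev regularity of the data goes down to $-d/2$, on all compact homogeneous spaces, on all closed manifolds of dimension at most $4$, and on manifolds with boundary of dimension at most $3$. The proof uses no dispersive estimate. It combines concentration of measure with a regularity property of conditional expectations. As an application we obtain scattering for small random data of negative regularity on $\R^d$.
\end{abstract}

\maketitle

\section{Introduction and results}

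\subsection{Introduction}
Let $H$ be either the harmonic oscillator $-\Delta+|x|^2$ on $X=\R^d$, or the operator $1-\Delta$ on a smooth compact connected Riemannian manifold $X$ of dimension $d$. If $X$ has a boundary, we impose the Dirichlet or the Neumann condition. Let $(\varphi_n)$ be an orthonormal basis with $H\varphi_n=\lambda_n\varphi_n$, and let $\HH^s$ be the space with norm $\|H^{s/2}u\|_{L^2}$. We study the problem
\begin{equation}\label{nls}
i\partial_tu=Hu+F(u),\qquad u(0)=u_0=\sum_n\gamma_ng_n\varphi_n,
\end{equation}
where the real and imaginary parts of the $g_n$ are independent standard Gaussians.

Take $\gamma_n=\lambda_n^{-\alpha/2}$. Almost surely, $u_0\in\HH^s$ if and only if
$$
s<\alpha-\frac d2\quad\text{($X$ compact)},\qquad\qquad s<\alpha-d\quad(X=\R^d).
$$
The random Sobolev inequalities of Burq--Lebeau \cite{BL} on manifolds, and of Poiret--Robert--Thomann \cite{PRT1} on $\R^d$, show that $u_0\in L^\infty$ as soon as $\alpha>d/2$. Compared with the usual embedding, they save $d/2$ derivatives in the first case and $d$ derivatives in the second. When $\alpha\le d/2$, the variance of the series is infinite at each interior point, $u_0$ is only a distribution, and $F(u_0)$ is not defined.

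The usual embedding into $L^\infty$ yields local well-posedness at once. It is natural to ask whether the random embedding does too. There are two obstacles: the linear flow does not preserve $L^\infty$, and the nonlinear flow does not preserve the independence of the coefficients.

The method of Bourgain \cite{Bo} and Burq--Tzvetkov \cite{BT} writes $u$ as the linear evolution plus a smoother remainder. For the harmonic oscillator with $d\ge2$, it gives local solutions for random data in $L^2(\R^d)$, that is for $\alpha>d$ (see \cite{PRT2}). This uses one half of the gain in \cite{PRT1}. Gibbs measures living just below $L^2$ were treated for $d=1$ in \cite{BTT}, and for radial data with $d=2$ in \cite{De}.

On flat tori, Deng--Nahmod--Yue \cite{DNY1,DNY2} developed a much finer theory, based on counting lattice points, which covers all odd powers in all dimensions. Far less is known in curved geometry. On $\mathbb S^2$ the Duhamel term is no smoother than the data \cite{BCLST}. Burq--Camps--Sun--Tzvetkov \cite{BCST1} nevertheless reached all $\alpha>1$ for the cubic equation on $\mathbb S^2$, using random averaging operators and the exact spectrum of the sphere. They also studied radial data in the ball \cite{BCST2}. On a general closed manifold, the deterministic theory \cite{BGT} for an odd power $p$ requires $s>\frac d2-\frac1{p-1}$.

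We answer the question above by a different method, in which the degree of $F$ plays no role.

\subsection{Main results of the paper}
Fix $\chi\in C_c^\infty(\R;[0,1])$ equal to $1$ near $0$, and set $S_N=\chi(4^{-N}H)$ for $N\in\N$. When $X$ is compact, $\chi=\one_{[0,1]}$ is also allowed.

\begin{defi}
The problem \eqref{nls} is \emph{almost surely well posed} if, almost surely, there is $T>0$ such that the solutions with data $S_Nu_0$ all exist on $[-T,T]$ and converge uniformly on $[-T,T]\times X$ as $N\to\infty$.
\end{defi}

The limit is then a bounded continuous solution of \eqref{nls}, in the Duhamel sense. If $X$ is compact it is the only bounded solution, by Gronwall's lemma in $L^2$.

\subsubsection{\bf The harmonic oscillator}

\begin{theo}\label{thmO}
Let $X=\R^d$ with $d\ge1$, let $F(u)=\pm|u|^{p-1}u$ with $p\ge3$ odd, and let $\gamma_n=\lambda_n^{-\alpha/2}$ with $\alpha>d/2$. Then \eqref{nls} is almost surely well posed.

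Moreover, for $r$ large, the sum of the terms of degree at most $r$ in the Picard expansion has a limit $w$ as $N\to\infty$, which does not depend on $\chi$. The solution $u$ is the only bounded solution such that $u-w\in C([-T,T];L^2)$.
\end{theo}

Thus every Sobolev regularity $s>-d/2$ is reached, instead of $s\ge0$ in \cite{PRT2}. The lens transform turns this local result into a global one for the equation without potential.

\begin{coro}\label{coroS}
Let $u_0$ and $p$ be as in Theorem \ref{thmO}, with $d(p-1)\ge4$. There is $c>0$ such that for all small $\delta>0$, with probability at least $1-e^{-c/\delta}$, the problem
$$
i\partial_\tau U+\Delta U=\pm|U|^{p-1}U,\qquad U(0)=\delta u_0,
$$
has a global solution with $\|U(\tau)\|_{L^\infty}\le C(1+|\tau|)^{-d/2}$. It is the uniform limit of the solutions with data $\delta S_Nu_0$. For every $s<-d/2$, $e^{-i\tau\Delta}U(\tau)$ converges in $\HH^s$ as $\tau\to\pm\infty$.
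\end{coro}

\subsubsection{\bf General compact manifolds}

\begin{theo}\label{thmM}
Let $X$ be compact, with $d\le3$ if it has a boundary. Let $F:\C\to\C$ be smooth with $F(0)=0$. Assume that
$$
|\gamma_n|\le C\lambda_n^{-\alpha/2},\qquad \alpha>\max(d/2,\,d-2).
$$
Then \eqref{nls} is almost surely well posed.
\end{theo}

Suppose that $\sum\gamma_n\varphi_n\in\HH^s$, and that on each dyadic block every $|\gamma_n|^2$ is at most a constant times their mean, as in \cite{PRT1}. By Weyl's law the bound on $\gamma_n$ then holds with $\alpha=s+d/2$. So in dimension $d\le4$ the theorem covers every $s>0$, for every metric and every nonlinearity, including the energy supercritical ones. For $d\ge5$ we only obtain $s>d/2-2$, and we do not know whether this restriction is necessary on a general manifold.

\subsubsection{\bf Homogeneous spaces}
With symmetry the restriction disappears, and the linear part may be arbitrary. Here the functions and the $g_n$ take values in $\C^\mu$.

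\begin{theo}\label{thmG}
Assume that a compact connected Lie group $\Gamma$ acts transitively on $X$ by isometries. Let $A$ be a self-adjoint operator and $Q$ a real-linear operator on $L^2(X;\C^\mu)$, both commuting with $H$ and with $\Gamma$. Suppose that $AH^{-B}$ and $H^{\alpha/2}Q$ are bounded for some $B$ and some $\alpha>d/2$. Let $F:\C^\mu\to\C^\mu$ be smooth with $F(0)=0$. Then the problem
$$
i\partial_tu=Au+F(u),\qquad u(0)=\sum_nQ(g_n\varphi_n),
$$
is almost surely well posed.
\end{theo}

Taking $A=H$ and $Q=H^{-\alpha/2}$, we obtain the whole range $s>0$ on every sphere and for every nonlinearity. The continuity of the solution is new even for the cubic equation on $\mathbb S^2$; compare \cite{BCST1,MSSZZ}.

The theorem also applies to $\Box u=F(u,\partial_tu,\nabla u)$ on $\mathbb T^d$, written as a system for $(u,\partial_tu,\nabla u)$. It gives solutions for Gaussian data in $\HH^s\times\HH^{s-1}$ for any $s>1$. On $\R^3$, for $F=|\nabla u|^2$ and with another randomisation, Bringmann \cite{Br} reached $s\ge1.984$.

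The condition $\alpha>d/2$ cannot be improved for the equations as they are written. Renormalised equations can sometimes be solved below this threshold, as in \cite{Bo,DNY1,DNY2}. We do not consider them.

\subsubsection{\bf The method}
Truncate $F$, so that the flow becomes Lipschitz on $L^2$. To bound the part of $u(t)$ at frequency $K$, we condition on the modes of $u_0$ below a slightly smaller frequency $K'$. The fluctuation of $u(t)$ around its conditional expectation is small in $L^\infty$, by concentration of measure.

The main point is that the conditional expectation has almost nothing at frequency $K$. By symmetry, differentiating it amounts to differentiating the solution along a motion of the modes below $K'$ only. Such derivatives, of any order, obey tame energy estimates which need nothing but the $L^\infty$ bound that we are proving. On a general manifold the symmetry is translation in time.

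Several ingredients come from earlier work. Conditioning on low frequencies is central in \cite{Br,DNY1}. For parabolic equations, Linares--Otto--Tempelmayr--Tsatsoulis \cite{LOTT} replaced diagrams by a spectral gap inequality and a separate study of the mean. Tame estimates go back to Moser \cite{Mo}, and the exchange of one time derivative for two space derivatives is used by Kato \cite{Ka}. Higher order Picard expansions for random data appear in \cite{BOP}.

\subsection{Notations and plan of the paper}
The constants $c,C>0$ may vary from one occurrence to the next. We write $\|\cdot\|_a$ for the norm of $L^a(X)$, and $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm. For $j\ge0$, $P_j$ is the spectral projector of $H$ on $[4^j,4^{j+1})$. We set $P_{-1}=0$ and $\EE_j=\Ran(P_0+\dots+P_j)$.

Section \ref{S2} states a general a priori bound and proves its probabilistic part. Section \ref{S3} treats the conditional expectations and completes its proof. Theorems \ref{thmM} and \ref{thmG} are deduced in Section \ref{S4}, and Theorem \ref{thmO} and its corollary in Section \ref{S5}. The tame estimate is proved in Appendix \ref{AppA}.

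\section{A general setting for probabilistic a priori bounds}\label{S2}

\subsection{Deterministic preliminaries}
Functions take values in $\C^\mu$. For $f\in\EE_j$ we have
\begin{equation}\label{bern}
\|f\|_\infty\le C2^{jd/2}\|f\|_2,\qquad \|f\|_2\le C2^{jd/2}\|f\|_\infty .
\end{equation}
The first inequality follows from the spectral function bound $\sum_{\lambda_n\le\lambda}|\varphi_n(x)|^2\le C\lambda^{d/2}$, which comes from the heat kernel (see \cite[Section 3]{PRT1}). The second is clear if $X$ is compact. On $\R^d$ it holds because $\||x|f\|_2\le2^{j+1}\|f\|_2$, so that most of the mass of $f$ lies in $\{|x|\le2^{j+2}\}$.

By the Sobolev embedding and \eqref{bern}, $\|\nabla f\|_\infty\le2^{C(j+1)}\|f\|_\infty$ on $\EE_j$. On $\R^d$ the same bound holds for $\||x|f\|_\infty$. Hence there is a set $X_j\subset X$ with
\begin{equation}\label{net}
\#X_j\le2^{C(j+1)},\qquad \|f\|_\infty\le2\max_{x\in X_j}|f(x)|\quad\text{for all }f\in\EE_j .
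\end{equation}
In particular $\dim\EE_j\le2^{C(j+1)}$.

We fix a pair $(\sigma,q)$. In most cases it is $(0,\infty)$. On a closed manifold we also allow $2\le q<\infty$ with $\sigma>d/q$; this serves only for Theorem \ref{thmM} with $d\ge4$. Set
$$
\|f\|_\Y=C_0\|H^{\sigma/2}f\|_q,
$$
where $C_0$ is chosen so that $\|f\|_\infty\le\|f\|_\Y$. By \eqref{bern},
\begin{equation}\label{bernY}
\|P_Jf\|_\Y\le C2^{J(d/2-d/q)}\|P_Jf\|_{\HH^\sigma}\le C2^{J(\sigma+d/2)}\|P_Jf\|_2 .
\end{equation}
We then fix $\alpha>\sigma+d/2$, a number $\eta\in(0,1)$ and an integer $k$ such that
\begin{equation}\label{param}
(1+\eta)(\sigma+d/2)+2\eta\le\alpha,\qquad k\eta\ge4(d+\sigma+2).
\end{equation}

Let $\X=\HH^{2k}$ if $X$ has no boundary. If it has one, we assume $d\le3$ and let $\X$ be the domain of $H$. In both cases $\X\subset\Y\cap L^2$. A smooth $F$ with $F(0)=0$ acts smoothly on $\X$, since it preserves the boundary condition, and
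$$
\|F(u)\|_\X\le C(\|u\|_\infty)\|u\|_\X .
$$
So the classical local theory in $\X$ is available: solutions depend smoothly on their data, and they continue as long as they stay bounded. We use this only qualitatively.

Finally, if the derivatives of $F$ of orders $1$ to $k$ are bounded by $\Lambda$, then
\begin{equation}\label{mult}
\|u\|_\Y\le1\quad\Longrightarrow\quad\|F'(u)f\|_{\HH^\sigma}\le C\Lambda\|f\|_{\HH^\sigma}.
\end{equation}
This is obvious for $\sigma=0$. Otherwise it holds because, for $q\ge2$ and $\sigma>d/q$, the space $W^{\sigma,q}$ is stable under smooth functions and multiplies $\HH^\sigma$ into itself \cite{RS}.

\subsection{The assumptions and the a priori bound}
Fix $B\ge1$, $\kappa\in(0,1]$ and a compact Lie group $\Gamma$.

\begin{assumption}\label{A1}\leavevmode
\begin{enumerate}[(i)]
\item $A$ is self-adjoint, commutes with $H$, and $\|AP_j\|\le2^{B(j+1)}$.
\item $0<T\le1$. The function $F(t,u)$ is smooth and compactly supported in $u$, its $u$-derivatives are continuous in $(t,u)$, and $F(t,0)=0$. Its $u$-derivatives of orders $1$ to $k$ are bounded by $T^{-\kappa}$.
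\item For each $j\ge0$, $\K_j$ is a Euclidean space of dimension at most $2^{B(j+1)}$. It carries an orthogonal representation $\pi_j$ of $\Gamma$ which is $2^{B(j+1)}$-Lipschitz.
\item $L_j:\K_j\to\Ran(P_{j-1}+P_j)$ is real-linear, and $\|L_j\|\le B2^{-\alpha j}$.
\end{enumerate}
\end{assumption}

Let $\Phi_t$ be the solution map, from time $0$ to time $t$, of $i\partial_tu=Au+F(t,u)$. It is defined on all of $L^2$, and by Gronwall's lemma
\begin{equation}\label{lip}
\|\Phi_tf-\Phi_tf'\|_2\le e\,\|f-f'\|_2,\qquad|t|\le T.
\end{equation}
Let $\xi=(\xi_j)_{j\ge0}$ be independent standard Gaussian vectors in the spaces $\K_j$. For $\eps>0$, set
$$
u^N(t)=\Phi_t\Big(\eps\sum_jS_NL_j\xi_j\Big).
$$
The sum is finite. We need one of two kinds of symmetry.

\begin{assumption}[Exact symmetries]\label{A2}
There is a set $\mathcal D$ of at most $B$ skew-adjoint operators with the following properties.
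\begin{enumerate}[(i)]
\item For $D\in\mathcal D$ and $t,z\in\R$, the operator $R_t(z)=e^{-itA}e^{zD}e^{itA}$ commutes with $f\mapsto F(t,f)$. It has the form $f\mapsto e^{i\phi}\,f\circ\tau$, where $\phi$ is a real function and $\tau$ preserves the measure of $X$.
\item For $D\in\mathcal D$ and $f\in\EE_j$, the map $z\mapsto e^{zD}f$ is smooth into $\X$, and $\|D^kf\|_2\le B2^{kj}\|f\|_2$. For all $f$,
\begin{equation}\label{ell}
\|P_Jf\|_2\le B2^{-kJ}\sum_{D\in\mathcal D}\|D^kf\|_2
\end{equation}
for all $J\ge1$, and also for $J=0$ if $X=\R^d$.
\item For each $D\in\mathcal D$ there are one-parameter subgroups $e^{zY_j}$ of $\pi_j(\Gamma)$, any finite number of which have a common period. With $\ad_jL=DL-LY_j$, they satisfy
$$
\sup_N\sum_j\|\ad_j^k(S_NL_j)\|_{HS}^2\le B .
$$
\end{enumerate}
\end{assumption}

\begin{assumption}[Time translation]\label{A3}
$X$ is compact, $A=H$, and $F$ does not depend on $t$. We have $\K_j=\Ran P_j$, $\Gamma=\R/2\pi\mathbb Z$ and $\pi_j(z)=e^{zD}$, where $D=-i\lfloor H\rfloor$ and $\lfloor\cdot\rfloor$ is the integer part. Each $L_j$ commutes with $D$, and
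\begin{equation}\label{kap}
d/2-d/q<2(1-\kappa).
\end{equation}
\end{assumption}

In this section and the next, constants depend only on $X$, $\mu$, $\chi$, $\Gamma$, $B$ and the exponents fixed above. In particular they do not depend on $F$, $T$, $N$ or $\eps$.

\begin{theo}\label{apriori}
Suppose that Assumption \ref{A1} holds, together with Assumption \ref{A2} or \ref{A3}. There are $c,C,\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$.
\begin{enumerate}[(i)]
\item For each $N$, with probability at least $1-e^{-c/\eps}$,
\begin{equation}\label{goal}
\|u^N(t)\|_\infty\le1,\quad\|P_Ju^N(t)\|_\Y\le C\eps^{1/2}2^{-cJ}\qquad(|t|\le T,\ J\ge0).
\end{equation}
\item Suppose in addition that
\begin{equation}\label{rate}
\E\sup_{|t|\le T}\|u^{N+1}(t)-u^N(t)\|_{\HH^{-d}}\le B2^{-N/B}\qquad\text{for all }N.
\end{equation}
Then, with probability at least $1-e^{-c/\eps}$, \eqref{goal} holds for all $N$ at once, and $u^N$ converges uniformly on $[-T,T]\times X$.
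\end{enumerate}
\end{theo}

\subsection{Concentration of the martingale increments}
Let $\E_j$ denote integration with respect to $\xi_{j+1},\xi_{j+2},\dots$ It gives a function defined for every $(\xi_0,\dots,\xi_j)$. For $j\ge1$ put
$$
y_j^N=\E_ju^N-\E_{j-1}u^N .
$$
Let $\mathcal N$ consist of the given integer $N$ in case (i) of Theorem \ref{apriori}, and let $\mathcal N=\N$ in case (ii). The product group $\Gamma^\N$ acts by $\theta\xi=(\pi_j(\theta_j)\xi_j)_j$, and it preserves the law of $\xi$.

\begin{lemm}\label{good}
For $\eps$ small there is a $\Gamma^\N$-invariant set $G\subset\prod_j\K_j$, compact for the product topology, such that $\P(G^c)\le e^{-c/\eps}$. For all $\xi\in G$, $N\in\mathcal N$ and $|t|\le T$,
\begin{align}
\|\eps H^{\sigma/2}S_NL_j\xi_j\|_\infty&\le\eps^{1/2}2^{-\eta j}&&(j\ge0),\label{G1}\\
\|H^{\sigma/2}P_Jy_j^N(t)\|_\infty&\le\eps^{1/2}2^{-\eta j}&&(j\ge1,\ J\le(1+\eta)j),\label{G2}\\
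\E_j\one_{G^c}&\le\exp(-c4^{\eta j}/\eps)&&(j\ge0).\label{G3}
\end{align}
\end{lemm}

\begin{proof}
Put $\rho_j=\eps^{-1/2}2^{B(j+1)}$. Let $G_j$ be the set of $\xi$ such that $|\xi_j|\le\rho_j$ and such that \eqref{G1} and \eqref{G2}, for this value of $j$, hold at every point $\theta\xi$. This set is closed and invariant, and it depends only on $\xi_0,\dots,\xi_j$. We claim that
\begin{equation}\label{claim}
\P(G_j^c\mid\xi_0,\dots,\xi_{j-1})\le\exp(-c4^{\eta j}/\eps)\quad\text{if }|\xi_i|\le\rho_i\text{ for all }i<j .
\end{equation}
The lemma then follows with $G=\bigcap_jG_j$, by summing \eqref{claim} over the first index at which a condition fails.

We use Gaussian concentration \cite{Le}: a $\lambda$-Lipschitz real function of a standard Gaussian vector differs from its mean by more than $a$ with probability at most $2e^{-a^2/2\lambda^2}$. This already disposes of the event $|\xi_j|>\rho_j$.

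Fix $N,t,\theta,J$ and $x\in X_J$. As a function of $\xi_j$, the value $H^{\sigma/2}P_Jy_j^N(t)(x)$ at the point $\theta\xi$ has mean zero. By \eqref{lip}, \eqref{bern} and \eqref{param}, its Lipschitz constant is at most
$$
C\eps\,2^{(\sigma+d/2)J-\alpha j}\le C\eps\,4^{-\eta j}.
$$
So its modulus exceeds $\frac14\eps^{1/2}2^{-\eta j}$ with probability at most $C\exp(-c4^{\eta j}/\eps)$. The same is true of the function in \eqref{G1} at any $x\in X_j$.

Next we discretise the parameters. Put $M=2^j/\eps$, and assume $|\xi_i|\le\rho_i$ for $i\le j$. By \eqref{bern}, it is enough to approximate $P_Jy_j^N(t)$ within $M^{-C_1}$ in $\HH^{-d}$, for a large constant $C_1$.

\emph{The parameter $\theta$.} By \eqref{lip}, the dependence on $(\theta_0,\dots,\theta_j)$ is $M^C$-Lipschitz. So $M^{C(j+1)}$ values suffice.

\emph{The time.} By \eqref{lip}, we have $\|y_j^N\|_2\le C\rho_j$ and $\|(\E_j-\E_{j-1})F(t,u^N)\|_2\le C\rho_j/T$. The equation then gives $\|\partial_tP_Jy_j^N\|_2\le M^C/T$. So $M^C$ values of $t$ suffice.

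\emph{The parameter $N$, in case (ii).} For $i\in\{j-1,j\}$, consider
$$
h=\sup_t\|\E_i(u^N-u^{N'})(t)\|_{\HH^{-d}} .
$$
This is a $C$-Lipschitz function of $(\xi_0,\dots,\xi_i)$, and $\E h\le C2^{-\min(N,N')/B}$ by \eqref{rate}. The dimension and the $\rho_i$ are at most $M^C$. Hence a ball of radius $M^{-2C_1}$ around any of the points under consideration has Gaussian measure at least $\exp(-M^C)$. Averaging over this ball gives
$$
h\le CM^{-2C_1}+C\exp(M^C)\,2^{-\min(N,N')/B}.
$$
So the values $N\le M^{C}$ suffice.

For \eqref{G1} the discretisation is simpler, since $S_NL_j=L_j$ for $N\ge j+C$. By \eqref{net} and a union bound, the probability in \eqref{claim} is at most $M^{C(j+1)}\exp(-c4^{\eta j}/\eps)$. This proves \eqref{claim} for $\eps$ small.
\end{proof}

\section{Some estimates for the conditional expectations}\label{S3}

Throughout this section $N\in\mathcal N$ is fixed. We write $u$ for $u^N$ and $L_j$ for $S_NL_j$.

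\subsection{A tame estimate in a parameter}
The following lemma is proved in Appendix \ref{AppA}. Only the derivative of top order appears on its right-hand side. This matters on $\R^d$, where the derivatives of lower order are not bounded in $L^2$ as $N\to\infty$.

\begin{lemm}\label{tame}
Let $T'\le T$. Let $v(t,z)=\Phi_tv_0(z)$ be a family of solutions in $C([-T',T'];\X)$, smooth in $z\in\R$, with $\|v(t,z)\|_\infty\le1$. Assume that $v(t,z+Z)=R_tv(t,z)$ for some $Z>0$, where each $R_t$ has the form $f\mapsto e^{i\phi}f\circ\tau$ of Assumption \ref{A2}. Then for $|t|\le T'$,
$$
\int_0^Z\|\partial_z^kv(t,z)\|_2^2\,dz\le C\int_0^Z\|\partial_z^kv_0(z)\|_2^2\,dz,
$$
with $C$ independent of $Z$.
\end{lemm}

\subsection{Frequency localisation}

\begin{prop}\label{loc}
Let $T'\le T$. Assume that for every $\xi\in G$,
\begin{equation}\label{boot}
u\in C([-T',T'];\X)\qquad\text{and}\qquad\sup_{|t|\le T'}\|u(t)\|_\Y\le1 .
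\end{equation}
Let $J\ge0$, $j=\lfloor J/(1+\eta)\rfloor$ and $|t|\le T'$. Then at every point of $G$, the function $m=\E_j[\one_Gu(t)]$ satisfies
$$
\|P_Jm\|_\Y\le C\eps^{1/2}2^{-cJ}.
$$
\end{prop}

Write $u(0)=u_{\rm lo}+u_{\rm hi}$, where $u_{\rm lo}=\eps\sum_{i\le j}L_i\xi_i\in\EE_j$. By \eqref{G1}, \eqref{bern} and \eqref{param},
\begin{equation}\label{lo}
\|u_{\rm lo}\|_2\le C\eps^{1/2}2^{jd/2}\quad\text{on }G,\qquad k(J-j)\ge2(d+\sigma+2)J .
\end{equation}
If $X$ is compact, \eqref{G1} also gives
\begin{equation}\label{data}
\|u(0)\|_{\HH^\sigma}\le C\eps^{1/2}\quad\text{on }G .
\end{equation}
Since $G$ is compact, we may differentiate under the expectations below.

\begin{proof}[Proof under Assumption \ref{A2}]
Fix $D\in\mathcal D$. By (i) and Duhamel's formula, $\Phi_te^{zD}=R_t(z)\Phi_t$. For $\xi\in G$, consider the data
$$
v_0(z)=e^{zD}\Big(u_{\rm lo}+\eps\sum_{i>j}L_ie^{-zY_i}\xi_i\Big).
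$$
The corresponding solution is $v(t,z)=R_t(z)u(t;\xi^z)$, where $\xi^z$ is obtained from $\xi$ by applying $e^{-zY_i}$ to $\xi_i$ for each $i>j$.

Since $G$ is invariant, $\xi^z\in G$, and so $\|v\|_\infty\le1$ by \eqref{boot}. Lemma \ref{tame} therefore applies, with $Z$ a common period of the finitely many groups $e^{zY_i}$ for which $L_i\neq0$. We have
$$
\partial_z^kv_0(z)=e^{zD}\Big(D^ku_{\rm lo}+\eps\sum_{i>j}(\ad_i^kL_i)e^{-zY_i}\xi_i\Big).
$$
By (ii), (iii) and \eqref{lo}, it follows that
$$
\E_j\|\partial_z^kv_0(z)\|_2^2\le C\eps\,2^{(2k+d)j}.
$$

The change of variables $\xi\mapsto\xi^z$ preserves $G$, the measure, and $\xi_0,\dots,\xi_j$. Hence
$$
\E_j[\one_Gv(t,z)]=R_t(z)m .
$$
The $k$-th derivative of the right-hand side has norm $\|D^ke^{itA}m\|_2$ for every $z$. By Jensen's inequality and Lemma \ref{tame},
$$
\|D^ke^{itA}m\|_2^2\le\E_j\Big[\frac{\one_G}Z\int_0^Z\|\partial_z^kv(t,z)\|_2^2\,dz\Big]\le C\eps\,2^{(2k+d)j}.
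$$
Since $e^{itA}$ commutes with $P_J$, \eqref{ell} gives
$$
\|P_Jm\|_2\le C\eps^{1/2}2^{jd/2}2^{-k(J-j)}.
$$
By \eqref{bernY} and \eqref{lo}, $\|P_Jm\|_\Y\le C\eps^{1/2}2^{-J}$.

In the remaining case, where $J=0$ and $X$ is compact, we have $\|m\|_2\le C\eps^{1/2}$ by \eqref{lip} and \eqref{data}.
\end{proof}

\begin{proof}[Proof under Assumption \ref{A3}]
\emph{Step 1. The flow almost commutes with $e^{zD}$.} We show that on $G$,
\begin{equation}\label{comm}
\|\Phi_te^{zD}u(0)-e^{zD}\Phi_tu(0)\|_{\HH^\sigma}\le C\eps^{1/2}|z|^{1-\kappa}.
\end{equation}
The function $f=e^{zD}u(0)$ is the datum of a point of $G$, so \eqref{boot} applies to it. By \eqref{mult} and Gronwall's lemma, the differential $d\Phi_t(f)$ has norm at most $C$ on $\HH^\sigma$. Writing $F(u)=\int_0^1F'(au)u\,da$ and using \eqref{data}, we find in the same way
$$
\|\Phi_tf\|_{\HH^\sigma}\le C\eps^{1/2},\qquad\|\Phi_tf-e^{-itH}f\|_{\HH^\sigma}\le C\eps^{1/2}T^{1-\kappa}.
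$$
The second bound proves \eqref{comm} for $|z|\ge T$.

For $|z|\le T$, write the equation as
$$
\partial_tu=Du+\mathcal R(u),\qquad\mathcal R(u)=-i(H-\lfloor H\rfloor)u-iF(u).
$$
It is autonomous. Differentiating $\Phi_t\Phi_hf=\Phi_{t+h}f$ at $h=0$ gives
$$
d\Phi_t(f)\big(Df+\mathcal R(f)\big)=D\Phi_tf+\mathcal R(\Phi_tf).
$$
Therefore
$$
\frac d{dz}\Big(e^{-zD}\Phi_te^{zD}u(0)\Big)=e^{-zD}\Big(\mathcal R(\Phi_tf)-d\Phi_t(f)\mathcal R(f)\Big).
$$
The right-hand side is $O(\eps^{1/2}T^{-\kappa})$ in $\HH^\sigma$. Since $|z|T^{-\kappa}\le|z|^{1-\kappa}$, we obtain \eqref{comm}.

\emph{Step 2. Rotation of the low modes.} For $\xi\in G$, let
$$
v(t,z)=\Phi_t(e^{zD}u_{\rm lo}+u_{\rm hi}).
$$
This family is $2\pi$-periodic in $z$, and it is bounded by $1$ because $G$ is invariant. Put $W(z)=\E_j[\one_Gv(t,z)]$. Lemma \ref{tame} and \eqref{lo} give
$$
\int_0^{2\pi}\|W^{(k)}(z)\|_2^2\,dz\le C\eps\,2^{(4k+d)j}.
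$$
Let $h=4^{-J-1}$, and let $\Delta_h^kW(0)=\sum_{l=0}^k(-1)^{k-l}\binom klW(lh)$. Then
$$
\|\Delta_h^kW(0)\|_2\le h^{k-1}\int_0^{kh}\|W^{(k)}(z)\|_2\,dz\le C\eps^{1/2}2^{2J+jd/2}\,2^{-2k(J-j)}.
$$

On the other hand, apply $e^{zD}$ to the $\xi_i$ with $i>j$. This change of variables shows that $W(z)=\E_j[\one_G\Phi_te^{zD}u(0)]$. So by \eqref{comm},
$$
\|\Delta_h^kW(0)-(e^{hD}-1)^km\|_{\HH^\sigma}\le C\eps^{1/2}h^{1-\kappa}.
$$
On the range of $P_J$ we have $\frac14\le h\lfloor H\rfloor\le1$. Thus $e^{hD}-1$ has a bounded inverse there, uniformly in $J$. With \eqref{bernY} and \eqref{lo}, this yields
$$
\|P_Jm\|_\Y\le C\eps^{1/2}\big(2^{-J}+2^{J(d/2-d/q-2(1-\kappa))}\big).
$$
We conclude by \eqref{kap}.
\end{proof}

\subsection{Proof of Theorem \ref{apriori}}
Assume \eqref{boot}, and let $J$, $j$, $t$ and $m$ be as in Proposition \ref{loc}. We work at a point of $G$. If $i>j$, then $J\le(1+\eta)i$. Hence by \eqref{G2},
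\begin{equation}\label{fluct}
\|P_J(u-\E_ju)\|_\Y\le\sum_{i>j}\|P_Jy_i^N\|_\Y\le C\eps^{1/2}2^{-\eta j}.
\end{equation}
To compare $\E_ju$ with $m$, we use the identity
$$
(\E_j\one_G)\,\E_ju=m+\E_j\big[\one_{G^c}(u-\E_ju)\big].
$$
By \eqref{G3}, $\E_j\one_G\ge1/2$. By \eqref{lip}, each coordinate of $P_Ju$ is a $C\eps$-Lipschitz function of $\xi$, so
$$
\E_j\|P_J(u-\E_ju)\|_2^2\le C\eps^22^{CJ}.
$$
The Cauchy--Schwarz inequality, \eqref{G3} and \eqref{bernY} now give
$$
\|P_J\E_ju\|_\Y\le2\|P_Jm\|_\Y+C\eps\,2^{CJ}\exp(-c4^{\eta j}).
$$
Since $j\ge J/2-1$, Proposition \ref{loc} and \eqref{fluct} imply
\begin{equation}\label{final}
\|P_Ju(t)\|_\Y\le C\eps^{1/2}2^{-cJ}.
\end{equation}
We sum over $J$. For $\eps$ small, we get $\|u(t)\|_\Y\le1/2$ for all $\xi\in G$ and $|t|\le T'$.

By \eqref{G1}, the hypothesis \eqref{boot} holds for $T'=0$. The data $u(0)$ with $\xi\in G$ form a compact subset of $\X$. By the local theory in $\X$ and the improvement from $1$ to $1/2$, the set of $T'\in[0,T]$ for which \eqref{boot} holds is open. It is closed, because bounded solutions continue in $\X$. So \eqref{boot} and \eqref{final} hold with $T'=T$. This proves \eqref{goal} on $G$ for every $N\in\mathcal N$.

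In case (ii), \eqref{rate} shows that $u^N$ converges almost surely in $C([-T,T];\HH^{-d})$. Each $P_Ju^N$ then converges uniformly, by \eqref{bern}. The uniform bound \eqref{goal} allows us to sum over $J$. \qed

\section{Application to compact manifolds}\label{S4}

In both theorems we take $\K_j=\Ran P_j$ and $\xi_j=P_j\sum_ng_n\varphi_n$. The operator $L_j$ is the restriction to $\K_j$ of the multiplier $\varphi_n\mapsto\gamma_n\varphi_n$, or of $Q$.

Fix a smooth, radial, compactly supported function $\vartheta$ on $\C^\mu$, equal to $1$ on the unit ball. Given $\eps>0$, we replace $F$ by
$$
F_\eps(v)=\eps\,\vartheta(v)F(v/\eps),
$$
and we choose $T=T(\eps)>0$ so small that Assumption \ref{A1}(ii) holds. As long as $\|u^N\|_\infty\le1$, the function $u^N/\eps$ solves the original equation with datum $S_Nu_0$.

By \eqref{lip} and Weyl's law,
$$
\E\sup_t\|u^{N+1}-u^N\|_2\le C\,\E\|(S_{N+1}-S_N)u_0\|_2\le C2^{-(\alpha-d/2)N}.
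$$
So \eqref{rate} holds. Once the symmetry assumption is checked, Theorem \ref{apriori} gives existence and uniform convergence on $[-T(\eps),T(\eps)]$, with probability at least $1-e^{-c/\eps}$. Letting $\eps\to0$ then proves almost sure well-posedness.

\begin{proof}[Proof of Theorem \ref{thmM}]
We use Assumption \ref{A3}, and only the exponents remain to be chosen. If $d\le3$, take $(\sigma,q)=(0,\infty)$ and $\kappa=1/8$. If $d\ge4$, the hypothesis $\alpha>d-2$ allows us to choose $q\ge2$ and $\sigma$ with
$$
d/2-2<d/q<\sigma<\alpha-d/2 .
$$
Then \eqref{kap} holds for $\kappa$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmG}]
We use Assumption \ref{A2}, with $(\sigma,q)=(0,\infty)$ and $\kappa=1$. Let $\pi_j$ be the natural action of $\Gamma$ on $\Ran P_j$. It is $C2^j$-Lipschitz.

The generators of periodic one-parameter subgroups are dense in the Lie algebra of $\Gamma$, since they are dense in that of each maximal torus. Choose a basis made of such generators, and let $\mathcal D$ be the set of the corresponding vector fields on $X$.

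The operator $R_t(z)=e^{zD}$ is the composition with an isometry, which gives (i). The fields span every tangent space, so $\sum_DD^{2k}$ is elliptic and its kernel consists of the constants. This gives \eqref{ell} for $J\ge1$, and the rest of (ii) is clear. Finally (iii) holds with $Y_j=D|_{\K_j}$, because then $\ad_j(S_NL_j)=0$.
\end{proof}

\section{Application to the harmonic oscillator}\label{S5}

Two new difficulties appear on $\R^d$. The translations of phase space are symmetries of the equation, but they do not preserve the law of $u_0$. Moreover, $u_0\notin L^2$ when $\alpha\le d$, so \eqref{rate} needs a proof.

We take $A=H$, $(\sigma,q)=(0,\infty)$ and $\kappa=1$. Put $s=\frac12(\alpha-d/2)$. Theorem \ref{apriori} will be applied with $\alpha-s>d/2$ in place of $\alpha$, and $\eta,k$ are chosen accordingly.

\subsection{Translations of phase space}
Let $\psi\in C_c^\infty((1/4,4))$ be real, with $\sum_{j\ge0}\psi(4^{-j}\lambda)^2=1$ for $\lambda\ge1$. Let $(h_m)_{m\ge0}$ be the one-dimensional Hermite functions. Put $\nu_j=4^{(k+d+2)(j+1)}$ and
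$$
\K_j={\rm span}_\C\{h_{m_1}\otimes\dots\otimes h_{m_d}:\ m_1,\dots,m_d\le\nu_j\},
$$
$$
L_j=H^{-\alpha/2}\psi(4^{-j}H)\big|_{\K_j}.
$$
Since $\K_j\supset\EE_j$, the series $\sum_jL_j\xi_j$ has the law of $u_0$. Our statements depend only on this law, so we may take $u_0=\sum_jL_j\xi_j$.

Let $a_l=(x_l+\partial_l)/\sqrt2$. In the $l$-th variable it acts by $a_lh_m=\sqrt m\,h_{m-1}$. Set
$$
\mathcal D=\{a_l-a_l^*,\ i(a_l+a_l^*)\ :\ 1\le l\le d\}=\{\sqrt2\,\partial_l,\ i\sqrt2\,x_l\ :\ 1\le l\le d\}.
$$
These operators generate a noncompact group. We approximate it by a compact one, following Holstein and Primakoff \cite{HP}. Define $b_l$ on $\K_j$, in the $l$-th variable, by
$$
b_lh_m=\sqrt{m\big(1-(m-1)/\nu_j\big)}\,h_{m-1}.
$$
Then $\sqrt{\nu_j}\,b_l$ is the lowering operator of the representation of $SU(2)$ of spin $\nu_j/2$. We obtain a $C\nu_j$-Lipschitz unitary representation $\pi_j$ of $\Gamma=SU(2)^d$ on $\K_j$. For $D\in\mathcal D$, we define $Y_j$ by replacing $a_l$ with $b_l$. The group $e^{zY_j}$ is contained in $\pi_j(\Gamma)$ and has period $2\pi\sqrt{\nu_j}\in2\pi\N$.

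\begin{lemm}\label{heis}
Suppose that $F(t,e^{i\phi}u)=e^{i\phi}F(t,u)$ for all real $\phi$. Then Assumption \ref{A2} holds, and more precisely
\begin{equation}\label{adk}
\|\ad_j^k(S_NL_j)\|_{HS}\le C2^{-\alpha j}.
\end{equation}
\end{lemm}

\begin{proof}
The operator $e^{-itH}De^{itH}$ is a real combination of $\partial_l$ and $ix_l$. It generates translations multiplied by phases, which gives (i). Property (ii) follows from the standard equivalence
$$
\|H^{k/2}f\|_2\simeq\sum_l\big(\|\partial_l^kf\|_2+\|x_l^kf\|_2\big).
$$

Write $S_NL_j=f(H)|_{\K_j}$. Uniformly in $N$, we have $|f^{(n)}|\le C_n2^{-\alpha j}4^{-nj}$. We also have
$$
[a_l,f(H)]=\big(f(H+2)-f(H)\big)a_l,\qquad[a_l^*,f(H)]=\big(f(H-2)-f(H)\big)a_l^*,
$$
and $[a_l,a_l^*]=1$. By induction, the $k$-fold commutator of $D$ with $f(H)$ is a finite sum of terms $f_n(H)\mathsf m$. Here $f_n$ is a finite difference of $f$ of order $n$, and $\mathsf m$ is a monomial of degree $2n-k$ in $a_l,a_l^*$. Each term has norm at most $C2^{-(\alpha+k)j}$ and rank at most $C4^{dj}$. Since $k\ge d$, this commutator is $O(2^{-\alpha j})$ in the Hilbert--Schmidt norm.

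Now
$$
\ad_j^k(S_NL_j)=\sum_{n=0}^k(-1)^n\binom knD^{k-n}f(H)Y_j^n,
$$
and the commutator is the same sum with $D$ in place of $Y_j$. We have $\|(a_l-b_l)h_m\|_2\le m^{3/2}/\nu_j$, and only the indices $m\le4^{j+1}+k$ are involved. So on $\K_j$ the two sums differ by $O(2^{(k+d+2-\alpha)j}/\nu_j)$ in the Hilbert--Schmidt norm. This proves \eqref{adk}, and with it (iii).
\end{proof}

\subsection{The Picard iterates}
Consider the equation
\begin{equation}\label{beta}
i\partial_tu=Hu+\beta(t)|u|^{p-1}u,\qquad|t|\le T\le1,
\end{equation}
where $\beta$ is continuous and $T\sup|\beta|\le1$. The constants below do not depend on $\beta$ or $T$.

The terms of its Picard expansion are indexed by $p$-ary trees. A leaf with datum $f$ stands for $e^{-itH}f$. A vertex with subtrees $\TT_1,\dots,\TT_p$ stands for
$$
-i\int_0^te^{-i(t-t')H}\beta(t')\big(\TT_1\overline{\TT_2}\TT_3\cdots\TT_p\big)(t')\,dt' .
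$$
The degree of a tree is its number of leaves. For a tree of degree $\ell$ and $\mathbf j=(j_1,\dots,j_\ell)$, let $\TT^N_{\mathbf j}$ be its value when the $i$-th leaf has datum $S_NL_{j_i}\xi_{j_i}$.

\begin{lemm}\label{tree}
For every tree, every $a\in[2,\infty]$ and every $\varrho<\infty$, uniformly in $N$ and $\mathbf j$,
$$
\Big\|\sup_t\|\TT^N_{\mathbf j}(t)\|_a\Big\|_{L^\varrho(\P)}\le C\,2^{(d/a)\min_ij_i}\;2^{-s(j_1+\dots+j_\ell)}.
$$
The same bound holds for a product $\TT_1\overline{\TT_2}\cdots\TT_p$, with $\mathbf j$ listing all its leaves.
\end{lemm}

\begin{proof}
We begin with $a=\infty$. The functions attached to the vertices of the tree form a vector $V$, which solves a triangular system of Schr\"odinger equations. Its polynomial nonlinearity commutes with multiplication by $e^{i\phi}$.

We make three changes to this system. We multiply the datum of the $i$-th leaf by $\eps_12^{sj_i}$, we multiply $\beta$ by a small constant $c_1$, and we multiply the nonlinearity by $\vartheta(V)$. By Lemma \ref{heis}, the new system satisfies Assumptions \ref{A1} and \ref{A2}, with exponent $\alpha-s$ and with $B$ independent of $\mathbf j$. By Theorem \ref{apriori}(i), $\|V\|_\infty\le1$ with probability at least $1-e^{-c/\eps_1}$. On this event the cutoff has no effect, and so
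$$
\mathsf Z:=c_1^{(\ell-1)/(p-1)}\eps_1^\ell\,2^{s(j_1+\dots+j_\ell)}\sup_t\|\TT^N_{\mathbf j}(t)\|_\infty\le1 .
$$

The variable $\mathsf Z$ is the norm of a Banach-valued Gaussian polynomial of degree at most $\ell$. By hypercontractivity \cite[Section 3.2]{PG}, $\|\mathsf Z\|_{L^\varrho}\le C_{\ell,\varrho}\|\mathsf Z\|_{L^2}$. The Paley--Zygmund inequality then gives
$$
\P\big(\mathsf Z\ge\tfrac12\|\mathsf Z\|_{L^2}\big)\ge c_\ell>0 .
$$
Fix $\eps_1$ with $e^{-c/\eps_1}<c_\ell$. Then $\|\mathsf Z\|_{L^2}\le2$, which proves the case $a=\infty$.

For $a=2$, follow the path from the root to a leaf with the smallest index $j_i$. Along this path use the unitarity of $e^{-itH}$ on $L^2$, and bound all the other factors in $L^\infty$. The leaf itself contributes
$$
C\|L_{j_i}\|_{HS}\le C2^{(d-\alpha)j_i}\le C2^{(d/2-s)j_i}.
$$
The other values of $a$, and the products, follow from H\"older's inequality.
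\end{proof}

\begin{prop}\label{conv}
Let $F(t,u)=\beta(t)\vartheta(u)|u|^{p-1}u$ and $0<\eps\le1$. Then \eqref{rate} holds, with $B$ independent of $\beta$, $T$ and $\eps$.
\end{prop}

\begin{proof}
Fix an integer $r\ge\max(p,d/s)$. Let $w^N$ be the sum of all the trees of degree at most $r$, with datum $\eps S_Nu_0$ on each leaf. Then
$$
(i\partial_t-H)w^N=\beta\big(|w^N|^{p-1}w^N-E^N\big),
$$
where $E^N$ is a finite sum of products $\TT_1\overline{\TT_2}\cdots\TT_p$ of total degree greater than $r$.

We expand the data in dyadic blocks. We use Lemma \ref{tree} with $a\in\{2r,\infty\}$ for $w^N$, and with $a=2$ for $E^N$. In each case
$$
\frac da\min_ij_i\le\frac s2(j_1+\dots+j_\ell),
$$
so the sums over $\mathbf j$ converge geometrically. The terms with $\max_ij_i\le N-C$ do not depend on $N$ or on $\chi$. Hence $w^N$ converges in $L^\infty_t(L^{2r}\cap L^\infty)$ and $E^N$ converges in $L^\infty_tL^2$, at the rate $2^{-cN}$ in every $L^\varrho(\P)$. The limits do not depend on $\chi$.

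The difference $\zeta^N=u^N-w^N$ vanishes at $t=0$ and solves
$$
(i\partial_t-H)\zeta^N=F(w^N+\zeta^N)-F(w^N)+\beta\big(f_0(w^N)+E^N\big),
$$
where $f_0(v)=(\vartheta(v)-1)|v|^{p-1}v$. Since $f_0$ vanishes on the unit ball, $|f_0(v)|+|f_0'(v)|\le C|v|^r$. From now on all norms include a supremum in $t$. Gronwall's lemma gives
$$
\|\zeta^N\|_2\le C\big(\|w^N\|_{2r}^r+\|E^N\|_2\big).
$$
We also have the pointwise bound
$$
|F(w+\zeta)-F(w)-F(w'+\zeta')+F(w')|\le C|\beta|\big(|\zeta-\zeta'|+|w-w'||\zeta|\big).
$$
A second application of Gronwall's lemma therefore gives
\begin{multline*}
\|\zeta^{N+1}-\zeta^N\|_2\le C\|E^{N+1}-E^N\|_2\\
+C\|w^{N+1}-w^N\|_\infty\big(\|\zeta^N\|_2+\|w^N\|_{2r}^r+\|w^{N+1}\|_{2r}^r\big).
\end{multline*}
The expectation of the right-hand side is $O(2^{-cN})$. Since $L^2+L^\infty\subset\HH^{-d}$, this proves \eqref{rate}.
\end{proof}

\subsection{Proof of the main results}
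By Lemma \ref{heis} and Proposition \ref{conv}, there is $c_2>0$ such that Theorem \ref{apriori}(ii) applies whenever $T\sup|\beta|\le c_2$. It gives the following statement for $\eps\le\eps_0$.

\medskip
\noindent$(*)$ \emph{With probability at least $1-e^{-c/\eps}$, the solutions of \eqref{beta} with data $\eps S_Nu_0$ exist on $[-T,T]$, are bounded by $1$, and converge uniformly.}

\begin{proof}[Proof of Theorem \ref{thmO}]
The function $u$ solves \eqref{nls} if and only if $\eps u$ solves \eqref{beta} with $\beta=\pm\eps^{1-p}$. Apply $(*)$ with $T=c_2\eps^{p-1}$, and let $\eps\to0$. This proves almost sure well-posedness.

The proof of Proposition \ref{conv} shows that $w^N$ and $\zeta^N$ converge almost surely. Thus $w$ exists and is independent of $\chi$, and $u-w\in C([-T,T];L^2)$. Two bounded solutions with this property have their difference in $C([-T,T];L^2)$. They coincide by Gronwall's lemma.
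\end{proof}

\begin{proof}[Proof of Corollary \ref{coroS}]
We use the lens transform, as in \cite{BTT,PRT2}. Put $t=\frac12\arctan2\tau$ and
$$
U(\tau,y)=(1+4\tau^2)^{-d/4}\,u\Big(t,\frac y{\sqrt{1+4\tau^2}}\Big)\exp\Big(\frac{i\tau|y|^2}{1+4\tau^2}\Big).
$$
Then $U$ solves the equation of the corollary if and only if $u$ solves \eqref{beta} on $(-\pi/4,\pi/4)$ with the coefficient
$$
\beta_0(t)=\pm|\cos2t|^{d(p-1)/2-2}.
$$
Moreover $e^{-i\tau\Delta}U(\tau)=e^{itH}u(t)$.

Since $d(p-1)\ge4$, the function $\beta_0$ is continuous and bounded by $1$. Let $C_2^{1-p}=c_2$. We apply $(*)$ to $C_2u$, with $T=1$, $\beta=c_2\beta_0$ and $\eps=C_2\delta$. This gives existence, uniform convergence and the decay of $\|U(\tau)\|_\infty$. Finally, $u\in C([-1,1];L^\infty)$, and $L^\infty$ is contained in every space $\HH^{s'}$ with $s'<-d/2$. So $e^{itH}u(t)$ converges in these spaces as $t\to\pm\pi/4$.
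\end{proof}

\appendix
\section{Proof of Lemma \ref{tame}}\label{AppA}

We prove a Gagliardo--Nirenberg inequality in $z$ by integration by parts, as in \cite[Section 12]{Ha}. Fix $t$. For $0\le l\le k$, let $n_l$ be the norm of $\partial_z^lv(t)$ in $L^{2k/l}([0,Z]\times X)$. These numbers are finite because $\X\subset L^2\cap L^\infty$, and $n_0\le1$.

Let $1\le l<k$, $a=2k/l$ and $f=\partial_z^{l-1}v(t)$. By the form of $R_t$, the function
$$
z\longmapsto\int_X|\partial_zf|^{a-2}\,{\rm Re}\langle f,\partial_zf\rangle\,dx
$$
is $Z$-periodic. So its derivative has integral zero over $[0,Z]$, which gives
$$
\iint|\partial_zf|^a\le(a-1)\iint|f|\,|\partial_zf|^{a-2}\,|\partial_z^2f| .
$$
By H\"older's inequality, $n_l^2\le2k\,n_{l-1}n_{l+1}$. The sequence $(2k)^{l^2/2}n_l$ is therefore logarithmically convex, and
$$
n_l\le Cn_0^{1-l/k}n_k^{l/k}\le Cn_k^{l/k}.
$$

By the chain rule, $\partial_z^k[F(t,v)]$ is a finite sum of terms
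$$
F^{(m)}(t,v)\big[\partial_z^{l_1}v,\dots,\partial_z^{l_m}v\big],\qquad l_i\ge1,\quad l_1+\dots+l_m=k .
$$
By H\"older's inequality, the norm of each term in $L^2([0,Z]\times X)$ is at most
$$
T^{-\kappa}n_{l_1}\cdots n_{l_m}\le CT^{-1}n_k .
$$
Since $e^{-itA}$ is unitary, Duhamel's formula gives
$$
n_k(t)\le n_k(0)+CT^{-1}\Big|\int_0^tn_k(t')\,dt'\Big| .
$$
Gronwall's lemma completes the proof. \qed

\end{document}
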